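\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\title{Square-Root Trade-offs for Partial Match\\ and Orthogonal Range Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Orthogonal range counting asks us to store $n$ points of $\R^d$ so that the number of points in a query box can be computed quickly. Partial match and online orthogonal vectors are special cases. In dimension $d=c\log n$, the best query time known with polynomial space is $n^{1-\Omega(1/(c\log c))}$, due to Chan (2017), even for deciding whether a partial match exists. Andoni, Jiang and Weinstein (2025) proved a lower bound of $n^{1-O(1/\sqrt c)}$ for list-of-points data structures. They left open whether a saving of order $1/\sqrt c$ in the exponent is attainable on worst-case inputs.

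We show that it is, up to logarithmic factors. For every fixed $\rho>0$ we give a deterministic data structure with space and preprocessing time $O(n^{1+\rho})$ that counts the points in any box exactly in time $n^{1-\Omega(1/(\sqrt c\log^{3/2}c))}$. The same bound holds for exact $\ell_\infty$ nearest neighbor search and, in expectation, for partial match with $c\log n$ wildcards in strings of any length. The data structure combines a sampling filter from density estimation with truncated inclusion--exclusion, and so it lies outside the list-of-points model. We also show that range sums in the semigroup model and output-sensitive reporting on a pointer machine require time $n^{1-O(1/c)}$. For those two tasks the earlier exponent is optimal up to logarithmic factors in $c$.
\end{abstract}

\section{Introduction}

In the orthogonal range counting problem we are given $n$ points in $\R^d$, and must build a data structure that returns the number of points in any axis-parallel query box. When the points lie in $\{0,1\}^d$, a box is a pattern in $\{0,1,\star\}^d$, where $\star$ is a wildcard. Deciding whether some point matches the pattern is the \emph{partial match} problem. Up to a factor of two in the dimension, partial match is equivalent to subset queries and to the online orthogonal vectors problem.

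These are basic problems in databases, text retrieval and packet classification, and they have been studied for fifty years~\cite{rivest,cip,cgl}. Range trees solve them well when $d$ is much smaller than $\log n$. The first difficult regime is $d=c\log n$ for a large constant $c$. Here a table of all Boolean queries takes space $n^{\Theta(c)}$, and a scan takes linear time. The goal is space close to $n$, or at least a fixed polynomial in $n$, together with query time $n^{1-\delta}$ for a saving $\delta=\delta(c)$ that is as large as possible.

\begin{table}[h]
\centering
\footnotesize
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
Saving $\delta$ & Problem & Comment & Reference\\
\hline
$\Omega(1/(c\log c))$ & boxes in $\R^d$ & randomized & \cite{chan}\\
$\Omega(1/(c\log^2c))$ & $c\log n$ wildcards, any length & randomized & \cite{ajw}\\
$\Omega(1/(c\log c))$ & partial match & deterministic & \cite{ggks}\\
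$O(1/\sqrt c)$ & partial match & \emph{lower bound}, list-of-points & \cite{ajw}\\
\hline
$\Omega(1/(\sqrt c\log^{3/2}c))$ & boxes in $\R^d$ & deterministic & Theorem~\ref{thm:main}\\
$\Omega(1/(\sqrt c\log^{3/2}c))$ & $c\log n$ wildcards, any length & Las Vegas & Theorem~\ref{thm:wild}\\
$O(1/c)$ & partial match sums, reporting & \emph{lower bound}, semigroup, pointer machine & Corollary~\ref{cor:models}\\
\hline
\end{tabular}
\caption{Known and new bounds for query time $n^{1-\delta}$, where $c$ is a large constant. The data structures use space $O(n^{1.1})$, and the lower bounds hold for any fixed polynomial space. For long strings, the costs of storing the input and reading the query are omitted. The new data structures count the answers and can return one of them.}
\label{tab:main}
\end{table}

Table~\ref{tab:main} lists the known bounds. Chan~\cite{chan} gave the first data structure with near-linear space and a positive saving for every constant $c$. Andoni, Jiang and Weinstein~\cite{ajw} obtained nearly the same saving when only the number of wildcards is bounded by $c\log n$. Gajulapalli, Golovnev, King and Saraogi~\cite{ggks} recently matched Chan's bound deterministically for Boolean inputs. The three constructions differ, but all have saving at most about $1/c$. In contrast, when $n$ orthogonality queries are known in advance, the polynomial method gives a saving of $\Omega(1/\log c)$ per query~\cite{awy}. That method evaluates all queries together by matrix multiplication.

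On the other side, \cite{ajw} showed that list-of-points data structures of polynomial size cannot save more than $O(1/\sqrt c)$. Their hard instance is random, and they suggested that the difference between random and worst-case inputs might explain the remaining gap. The possibility of a better worst-case bound is also raised in~\cite{ggks}. This leaves the following question: \emph{can a data structure of polynomial size save about $1/\sqrt c$ on every input, or is $1/c$ the limit?}

\begin{itemize}[leftmargin=*]
\item \textbf{Upper bound:} We obtain a saving of $\Omega(1/(\sqrt c\log^{3/2}c))$ with space $O(n^{1+\rho})$ for any fixed $\rho>0$ (Theorem~\ref{thm:main}). The data structure is deterministic, accepts real coordinates, and returns exact counts. For larger space, $1\le\rho\le c$, its saving is $\sqrt{\rho/c}$ up to logarithmic factors, compared with $\rho/c$ in~\cite{ggks}. The same improvement applies to exact $\ell_\infty$ nearest neighbor search, studied in~\cite{chan}, and to the bounded-wildcard problem of~\cite{ajw}.

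The starting point is the idea behind the density estimation data structure of Aamand et al.~\cite{aamand}. A few samples from a flat distribution always lie in its support, and are exponentially unlikely to all lie in a substantially different support. Thus short subset queries can filter the candidates. We exchange the roles of data and query: each stored set is treated as a flat distribution, and is filed under a few of its own samples. Such a filter needs a gap, and exact search has none, since a point may miss the box in a single coordinate. We supply the gap by inclusion--exclusion. The points that miss the box in only a few coordinates cancel in a short signed sum of stored counts, so they need not be inspected.

\item \textbf{Lower bound:} We show that the saving is $O(1/c)$ for every polynomial-size data structure that writes the answer as a union of stored subsets, even if these subsets depend on the data. The same holds for pointer machines that report all $k$ answers in time $O(n^{1-\delta}+k)$ (Corollary~\ref{cor:models}). This helps to explain why the earlier constructions, which all support reporting, stop near $1/c$. As in~\cite{aamand}, the hard instance consists of random sets and a query made of independent samples.

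\item \textbf{Open Questions:} Our data structure depends on the data and subtracts counts, so the lower bound of~\cite{ajw} does not apply to it. We reach the exponent of that bound up to logarithmic factors, but do not prove optimality among all data structures. Is a saving of $c^{-0.49}$ possible, even on random instances? Can the factor $\log^{3/2}c$ be removed? Can the decision problem be solved with saving near $1/\sqrt c$ without subtraction?
\end{itemize}

\section{Preliminaries and Roadmap for the Upper Bound}\label{sec:prelim}

\paragraph{Notation:}
Logarithms have base $e$ unless a base is shown. We write $[k]=\{1,\dots,k\}$, and use the standard bound $\binom{N}{\le k}=\sum_{i\le k}\binom Ni\le(eN/k)^k$ for $1\le k\le N$. Collections may have repeated members, which are counted with multiplicity. We work on a RAM with words of logarithmic length, in which a real coordinate occupies one cell and two coordinates can be compared in constant time. Every bound on preprocessing time is also a bound on space.

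For the upper bounds, $d$ and $t$ are integers with $d\ge\log n$ and $1\le t\le d$, and
\[
M=(2d/t)^t.
\]
We have $M\ge 2^t$. Also $M\ge2d$, because $t\log(2d/t)$ is concave in $t$ and is at least $\log(2d)$ at $t=1$ and $t=d$. Hence $M^{O(1)}$ absorbs factors $d^{O(1)}$, $2^{O(t)}$, and $\binom N{\le t}$ for $N=O(d)$. All constants hidden in the upper bounds are absolute. In the end $t$ will be a small multiple of $\log n/\log c$, so that $M^{O(1)}$ is a small power of $n$.

The map $x\mapsto(x,-x)$ turns a box query into a one-sided query in twice the dimension. It therefore suffices to solve the following problem.

\begin{definition}[Dominance counting]
\leavevmode
\begin{enumerate}[leftmargin=*]
\item The input is a collection $P$ of $n$ points in $\R^d$.
\item A query is a point $q\in\R^d$.
\item The answer is the number of $x\in P$ with $x\le q$, meaning that $x_i\le q_i$ for all $i$.
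\end{enumerate}
\end{definition}

We will reduce it to a problem in which each stored object has only $L\le d$ conditions left to check.

\begin{definition}[Containment counting for sets of size $L$]\label{def:contain}
Fix a totally ordered universe with constant-time comparisons.
\begin{enumerate}[leftmargin=*]
\item The input is a nonempty collection $X$ of at most $n$ subsets of the universe, each of size at most $L$.
\item A query is a union $Q$ of at most $d$ intervals. The elements of $x\setminus Q$ are the \emph{violations} of $x$, and $m(x)=|x\setminus Q|$.
\item The answer is the number of $x\in X$ with $m(x)=0$.
\end{enumerate}
\end{definition}

For a set $\sigma$ of positive integers, $x[\sigma]$ denotes the elements of $x$ whose rank within $x$ belongs to $\sigma$. Ranks larger than $|x|$ are ignored. A \emph{list} is a nonempty subcollection of the input, stored explicitly together with its size.

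Sets of size at most $t$ can be handled by range trees. The next lemma follows from their standard analysis in non-constant dimension, which is also used in~\cite{chan}. A proof is given in Appendix~\ref{app:prelim}. The lemma allows $d+1$ intervals so that it applies to the complement of a query as well.

\begin{lemma}[Very short sets]\label{lem:range}
Let $X$ be a collection of at most $n$ sets, each of size at most $t$. In deterministic time $|X|M^{O(1)}$ one can build lists with the following property. For every union $Q$ of at most $d+1$ intervals, $\{x\in X:x\subseteq Q\}$ is a disjoint union of $M^{O(1)}$ of these lists, and pointers to them can be found in time $M^{O(1)}$.
\end{lemma}

\paragraph{Roadmap:}
With space $nM^{O(1)}$, a decision tree reduces dominance counting to containment counting for sets of size $L$, and leaves only $n\exp(-\Omega(tL/d))$ points to be scanned. Taking $L=t$ and applying Lemma~\ref{lem:range} recovers the known saving of $1/c$, up to logarithmic factors. Our main step is to solve containment counting for all $L$ between $t$ and $d$ while inspecting only $n\exp(-\Omega(t^2/L))$ sets. The two costs balance at $L\approx\sqrt{td}$, where the exponent is $t\sqrt{t/d}\approx\log n/(\sqrt c\log^{3/2}c)$.

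\section{A data structure for orthogonal range counting}\label{sec:upper}

For $c\ge2$ and $1/c\le\rho\le c$, define
\[
\delta(c,\rho)=\frac{\min\{\rho,1\}}{\log^{3/2}c}\sqrt{\frac\rho c}.
\]
This section proves the following theorem, in which $c$ and $\rho$ may depend on $n$.

\begin{theorem}[Orthogonal range counting]\label{thm:main}
Let $d=c\log n$ with $c\ge2$, and let $1/c\le\rho\le c$. Any $n$ points in $\R^d$ can be preprocessed deterministically in time $O(nd+n^{1+\rho})$ so that the number of points in a query box can be computed in worst-case time
\[
d^{O(1)}\,n^{1-\Omega(\delta(c,\rho))}.
\]
If the box is nonempty, a point in it can be returned within the same bounds.
\end{theorem}

The first ingredient is the reduction to short sets. It is a deterministic, weighted variant of Chan's lopsided $k$-d tree~\cite{chan}. Related reductions for Boolean inputs appear in~\cite{ajw,ggks}, and bounding a tree by the few positive answers on each path is familiar from the container method~\cite{kw}. Order $[d]\times\R$ lexicographically. For $q\in\R^d$, let $Q_q=\{(i,v):v\le q_i\}$, which is a union of $d$ intervals.

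\begin{theorem}[Reduction from dominance to containment]\label{thm:reduction}
Let $s$ and $L$ be integers in $[t,d]$, and let $P$ consist of $n$ points in $\R^d$. In deterministic time $n(2d/t)^{O(s)}$ one can build a family of \emph{buckets}. A bucket is a subcollection of $P$ in which each point $x$ is represented by a set $\tilde x\subseteq[d]\times\R$ of size at most $L$, which may depend on the bucket. Given $q$, one can find in time $d^{O(1)}$ pointers to $d^{O(1)}$ buckets and to a stored subcollection $R\subseteq P$ such that:
\begin{enumerate}[leftmargin=*]
\item these buckets and $R$ are pairwise disjoint, and together contain every $x\in P$ with $x\le q$;
\item $|\tilde x\setminus Q_q|=|\{i:x_i>q_i\}|$ for each point $x$ in these buckets;
\item $|R|\le n\exp(-sL/(2d))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\lambda=sL/d^2\le1$ and $p=L/(2d)$. We build a binary tree. Each node receives a collection of active points, and a set $U(x)\subseteq[d]$ of \emph{open} coordinates for each of them. The root receives $P$ with all coordinates open. The \emph{weight} of an active point is $(1+\lambda)^{|U(x)|}$.

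A node first moves every active point with $|U(x)|\le L$ to its own bucket, where it is represented by $\tilde x=\{(i,x_i):i\in U(x)\}$. Let $\Phi$ be the total weight of the points that remain active. If $\Phi\le n(1+\lambda)^{-d}$, the node is a leaf and stores these points.

Otherwise, since each active point has more than $L$ open coordinates, some coordinate $i$ is open for points of total weight at least $(L/d)\Phi=2p\Phi$. Let $\theta$ be a weighted median of $x_i$ over these points. Those with $x_i\ge\theta$ have weight at least $p\Phi$, and so do those with $x_i\le\theta$. The node has two children.
\begin{itemize}[leftmargin=*]
\item The \emph{deleting} child serves queries with $q_i<\theta$. It receives the active points except those with $x_i\ge\theta$. Their total weight is at most $(1-p)\Phi$.
\item The \emph{closing} child serves queries with $q_i\ge\theta$. It receives all active points, with $i$ removed from $U(x)$ whenever $x_i\le\theta$. A removal decreases the weight of a point by a fraction $\lambda/(1+\lambda)\ge\lambda/2$, so the total weight is at most $(1-p\lambda/2)\Phi$.
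\end{itemize}

Consider an internal node reached by $a$ deleting steps and $b$ closing steps. Then
\[
n(1+\lambda)^{-d}<\Phi\le n(1+\lambda)^d\exp(-pa-p\lambda b/2),
\]
and so $pa+p\lambda b/2<2\lambda d$. This gives $a<4s$ and $b<8d^2/L$. Hence every node has depth at most $h=\lceil12d^2/t\rceil$, and the path to it has at most $4s$ deleting steps. A node is determined by its depth and the positions of those steps. The number of nodes is therefore at most
\[
(h+1)\binom h{\le4s}\le(h+1)\Big(\frac{eh}{4s}\Big)^{4s}=(2d/t)^{O(s)},
\]
where we used $s\ge t$. The weights are rationals with $d^{O(1)}$ bits and common denominator $d^{2d}$, so each node takes time $nd^{O(1)}$ to build.

A query follows its path from the root, selects the buckets on that path, and lets $R$ be the active points stored at the leaf. A point deleted on this path has $x_i\ge\theta>q_i$, which proves the first property. A coordinate closed on this path has $x_i\le\theta\le q_i$, which proves the second. All weights are at least one, so $|R|\le n(1+\lambda)^{-d}\le ne^{-\lambda d/2}$, which is the third.
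\end{proof}

The second ingredient is the main technical result of the paper.

\begin{theorem}[Containment counting]\label{thm:short}
For every integer $L\in[t,d]$, containment counting for sets of size $L$ has a deterministic data structure with preprocessing time $|X|M^{O(1)}$ and query time
\[
M^{O(1)}+d^{O(1)}|X|\exp\big(-t^2/(4L)\big).
\]
\end{theorem}

We prove it from two lemmas. The first removes sets with many violations. It is the sampling filter of~\cite{aamand}, applied to the stored sets. Filters of this kind were developed earlier for approximate set similarity search~\cite{cp,ak}.

\begin{lemma}[Sampling]\label{lem:sample}
Let $t\le L$ and $|x|\le L$, and let $\sigma$ be a uniformly random $t$-element subset of $[L]$. If $m(x)=0$, then $x[\sigma]\subseteq Q$ always. In general, $\Pr[x[\sigma]\subseteq Q]\le\exp(-t\,m(x)/L)$.
\end{lemma}

\begin{proof}
The event occurs exactly when $\sigma$ avoids the ranks of the $m=m(x)$ violations. Its probability is $\binom{L-m}{t}/\binom Lt\le(1-m/L)^t$.
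\end{proof}

The second lemma counts exactly on any collection, and is fast when most sets have few violations. It evaluates a low-degree polynomial that is correct on most sets and then repairs the errors. Decompositions of this type are used in the study of matrix rigidity~\cite{aw}. A data structure has the additional task of \emph{finding} the errors. We do this with a pigeonhole covering, that is, a Tur\'an system; see~\cite{ahle} for their use in similarity search.

\begin{lemma}[Cancellation]\label{lem:cancel}
Let $B$ and $r$ be positive integers with $Br\le t$. Let $Y$ be a nonempty collection of at most $n$ sets, each of size at most $d$. After deterministic preprocessing in time $|Y|M^{O(1)}$, the following can be computed for any union $Q$ of at most $d$ intervals:
\begin{enumerate}[leftmargin=*]
\item the number $W(Y)=\sum_{x\in Y}\binom{m(x)}r$, in time $M^{O(1)}$;
\item the number of $x\in Y$ with $x\subseteq Q$, in time $M^{O(1)}+d^{O(1)}B^{-r}W(Y)$.
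\end{enumerate}
\end{lemma}

\begin{proof}
For each $\tau\subseteq[d]$ with $|\tau|\le t$, apply Lemma~\ref{lem:range} to the sets $x[\tau]$, where $x$ ranges over the members of $Y$ with $\tau\subseteq[\,|x|\,]$. There are $M^{O(1)}$ choices of $\tau$. Querying these structures with the complement of $Q$ expresses each collection
\[
Y_\tau=\{x\in Y:\ \tau\subseteq[\,|x|\,]\text{ and }x[\tau]\cap Q=\emptyset\}
\]
as a disjoint union of lists. In particular, we obtain all the numbers $N_\tau=|Y_\tau|$ in time $M^{O(1)}$. For each $i\le t$, a set $x$ belongs to $Y_\tau$ for exactly $\binom{m(x)}i$ sets $\tau$ of size $i$. Thus $W(Y)=\sum_{|\tau|=r}N_\tau$, which proves the first part.

The sum $\sum_{i=0}^t(-1)^i\binom mi$ equals $1$ for $m=0$. For $m\ge1$ it equals $(-1)^t\binom{m-1}t$, which is zero when $m\le t$. Summing over $Y$ gives
\begin{equation}\label{eq:ie}
|\{x\in Y:x\subseteq Q\}|=\sum_{|\tau|\le t}(-1)^{|\tau|}N_\tau-(-1)^t\sum_{x\in Y:\ m(x)>t}\binom{m(x)-1}t .
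\end{equation}
The first sum is known. It remains to find all sets with more than $t$ violations.

Under a uniformly random coloring $\chi:[d]\to[B]$, an $r$-element set is monochromatic with probability $B^{1-r}$. Hence some coloring satisfies
\begin{equation}\label{eq:color}
\sum_{\substack{|\tau|=r\\ \tau\text{ monochromatic}}}N_\tau\le B^{1-r}W(Y).
\end{equation}
The query algorithm finds one by the method of conditional expectations. Given a partial coloring, the probability that $\tau$ becomes monochromatic is zero or a power of $1/B$. Each of the $dB$ conditional expectations needed can therefore be computed exactly from the numbers $N_\tau$ in time $M^{O(1)}$.

If $m(x)>t\ge Br$, then $r$ violations of $x$ have ranks of the same color. So $x\in Y_\tau$ for some monochromatic $\tau$ of size $r$. We enumerate these collections $Y_\tau$, remove repeated identifiers by sorting, and compute $m(x)$ directly for each set found. This determines the last sum in~\eqref{eq:ie}. Each enumerated entry costs $d^{O(1)}$, so the time bound follows from~\eqref{eq:color} and $B\le d$.
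\end{proof}

Algorithms~\ref{alg:pre} and~\ref{alg:query} combine the two lemmas. No random bits are needed: we store the filter for every possible sample $\sigma$, and the first part of Lemma~\ref{lem:cancel} lets the query select a good one.

\begin{algorithm}[t]
\caption{Containment counting (preprocessing)}\label{alg:pre}
\begin{algorithmic}[1]
\State \textbf{Input}: A collection $X$ of sets of size at most $L$, and parameters $t,B,r$.
\For{each $t$-element set $\sigma\subseteq[L]$}
\State Build the lists of Lemma~\ref{lem:range} for the samples $x[\sigma]$, $x\in X$.
\For{each of these lists $Y$}
\State Build the structure of Lemma~\ref{lem:cancel} on the full sets $x$ whose samples are in $Y$.
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[t]
\caption{Containment counting (query)}\label{alg:query}
\begin{algorithmic}[1]
\State \textbf{Input}: A union $Q$ of at most $d$ intervals.
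\For{each $t$-element set $\sigma\subseteq[L]$}
\State $\mathcal Y_\sigma\gets$ the lists that partition $\{x\in X:x[\sigma]\subseteq Q\}$ \Comment{Lemma~\ref{lem:range}}
\State $W_\sigma\gets\sum_{Y\in\mathcal Y_\sigma}W(Y)$ \Comment{Lemma~\ref{lem:cancel}, part 1}
\EndFor
\State $\sigma^*\gets$ a minimizer of $W_\sigma$
\State \textbf{Return} $\sum_{Y\in\mathcal Y_{\sigma^*}}|\{x\in Y:x\subseteq Q\}|$ \Comment{Lemma~\ref{lem:cancel}, part 2}
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Set $\alpha=t/L\le1$, $B=\lceil3/\alpha\rceil\le4/\alpha$ and $r=\lfloor t/B\rfloor$. Then $Br\le t$ and $r>t^2/(4L)-1$. If $r=0$, a scan meets the claimed bound. Otherwise we use Algorithms~\ref{alg:pre} and~\ref{alg:query}.

There are $\binom Lt\le M^{O(1)}$ choices of $\sigma$, and the lists for each have total size $|X|M^{O(1)}$. This gives the preprocessing bound. For every $\sigma$, a set contained in $Q$ lies in exactly one list of $\mathcal Y_\sigma$, so the answer is correct. The query time is $M^{O(1)}+d^{O(1)}B^{-r}W_{\sigma^*}$.

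For all integers $m\ge0$,
\begin{equation}\label{eq:moment}
\binom mr\alpha^r\le(1+\alpha)^m\le e^{\alpha m}.
\end{equation}
By Lemma~\ref{lem:sample} and~\eqref{eq:moment},
\[
W_{\sigma^*}\le\E_\sigma[W_\sigma]\le\sum_{x\in X}\binom{m(x)}re^{-\alpha m(x)}\le|X|\alpha^{-r}.
\]
Since $\alpha B\ge3$, we conclude that $B^{-r}W_{\sigma^*}\le3^{-r}|X|\le|X|\exp(1-t^2/(4L))$.
\end{proof}

It remains to balance the reduction against Theorem~\ref{thm:short}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Doubling $c$ changes $\delta(c,\rho)$ by at most a constant factor, so we may consider dominance counting. First let $t\le s\le d$ be arbitrary positive integers, and set $L=\lceil t\sqrt{d/s}\,\rceil$. Then $t\le L\le d$ and $L\le2t\sqrt{d/s}$. Consequently
\begin{equation}\label{eq:balance}
\frac{sL}d\ge t\sqrt{s/d}\qquad\text{and}\qquad\frac{t^2}L\ge\frac t2\sqrt{s/d}.
\end{equation}
Apply Theorem~\ref{thm:reduction}, and build the structure of Theorem~\ref{thm:short} on each nonempty bucket. This takes time $n(2d/t)^{O(s)}$. To answer $q$, scan $R$ and query each selected bucket with $Q_q$. The first two properties in Theorem~\ref{thm:reduction} show that the sum of the counts is correct. The selected buckets are disjoint, so by~\eqref{eq:balance} the query time is
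\begin{equation}\label{eq:time}
M^{O(1)}+d^{O(1)}\,n\exp\Big(-\frac t8\sqrt{s/d}\Big).
\end{equation}
To return a point, place the input at the leaves of a balanced binary tree, and build a counting structure with the same $s$ and $t$ for every subtree. A query descends into a child with a positive count. Both bounds grow by a factor $O(\log n)=O(d)$, which they absorb.

Now let $\gamma>0$ be a small absolute constant and choose
\begin{equation}\label{eq:params}
t=\Big\lfloor\frac{\gamma\min\{\rho,1\}\log n}{\log c}\Big\rfloor,\qquad
s=\Big\lfloor\frac{\gamma\rho\log n}{\log c}\Big\rfloor.
\end{equation}
If $t=0$, then $\delta(c,\rho)\log n=O(1)$, and it suffices to store the points and scan them. Otherwise $1\le t\le s\le d$, and each floor loses at most a factor of two. Since $\rho\ge1/c$, we have $2d/t\le4c^2(\log c)/\gamma$, and hence $\log(2d/t)=O(\log(1/\gamma)\log c)$. Therefore
\[
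(2d/t)^{O(s)}\le n^{O(\gamma\log(1/\gamma))\rho}\qquad\text{and}\qquad M^{O(1)}\le n^{O(\gamma\log(1/\gamma))}.
\]
For $\gamma$ small enough, these are at most $n^\rho$ and $n^{1/2}$ respectively. Finally, $t\sqrt{s/d}=\Omega(\delta(c,\rho)\log n)$ and $\delta(c,\rho)=O(1)$, so~\eqref{eq:time} has the claimed form.
\end{proof}

\begin{corollary}[Exact $\ell_\infty$ nearest neighbor]
If coordinates can also be added and subtracted in constant time, then an exact $\ell_\infty$ nearest neighbor of a query point can be found within the bounds of Theorem~\ref{thm:main}, with $O(dn\log n)$ additional preprocessing time.
\end{corollary}

\begin{proof}
Sort the input in each coordinate. The distance from $q$ to its nearest neighbor is one of the numbers $\pm(x_i-q_i)$, and these form $2d$ implicitly sorted arrays. In each array, use binary search to find the least nonnegative value $u$ for which the box $q+[-u,u]^d$ contains an input point. Return a point in the smallest box found. This takes $O(d\log n)$ box queries.
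\end{proof}

Theorem~\ref{thm:short} does not depend on the size of the universe. This makes it possible to replace the dimension by the number of wildcards, which is the setting of~\cite{cgl,ajw}. The proof is in Appendix~\ref{app:wild}.

\begin{theorem}[Partial match with few wildcards]\label{thm:wild}
Let $w=c\log n$ be an integer with $c\ge2$, and let $1/c\le\rho\le c$. Any $n$ strings in $\{0,1\}^D$ can be preprocessed by a randomized algorithm in time $O(nD+n^{1+\rho})$ so that the following holds. For every fixed pattern with at most $w$ wildcards, the number of matching strings, and a matching string if there is one, can be computed in expected time
\[
O(D)+w^{O(1)}n^{1-\Omega(\delta(c,\rho))}.
\]
The answer is always correct.
\end{theorem}

\begin{remark}\label{rem:group}
Suppose the points carry weights in an abelian group. If each list also stores its total weight, the weighted form of~\eqref{eq:ie} gives the total weight in a box within the bounds of Theorem~\ref{thm:main}. The choices of $\sigma^*$ and $\chi$ still use the unweighted counts. The next section shows that this bound cannot be attained without subtraction.
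\end{remark}

\section{Lower bounds for semigroup sums and for reporting}\label{sec:lower}

In this section $a$ and $c$ are constants and $n$ tends to infinity. We use two classical models of range searching~\cite{chazelle}. Both allow the data structure to depend arbitrarily on the input.

\begin{definition}[Semigroup and pointer machine data structures]
\leavevmode
\begin{enumerate}[leftmargin=*]
\item A \emph{semigroup data structure} stores the total weights of some subsets of the input. It must express the set of matches of each query as a union of stored subsets. Its size is the number of stored subsets, and its query time is the number of subsets in the union.
\item A \emph{pointer machine data structure} is a rooted directed graph of outdegree at most two, in which each node holds at most one input point. A query explores nodes by following edges from the root, and must reach a copy of every match. The size is the number of nodes, and the query time is the number of nodes explored.
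\end{enumerate}
\end{definition}

Both lower bounds come from one statement: for some query with many matches, every stored subset either contains only a constant number of them or consists mostly of non-matches.

\begin{theorem}[Lower bound for stored subsets]\label{thm:lower}
Fix an integer $a\ge1$ and a real $c\ge150a$. For all large $n$ there is a set $P$ of $n$ binary strings of a common length at most $c\log n$ with the following property. For every family $\mathcal F$ of at most $n^a$ subsets of $P$, there is a partial match query such that:
\begin{enumerate}[leftmargin=*]
\item it has at least $\frac12n^{1-84a/c}$ matches in $P$;
\item every $Y\in\mathcal F$ contains either fewer than $2c$ matches, or at most $e\,n^{-a/(2c)}|Y|$ matches.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $b=\lfloor c/6\rfloor$, $\beta=8b$ and $\ell=\lceil4\log_2n\rceil$. Then $b\ge25a$, $b\ge c/7$ and $\beta<2c$, and $\ell\le6\log n$ for large $n$. Draw $n$ independent uniform words from $[b]^\ell$. Encode a word $x$ by the indicator vector of $\{(i,x_i):i\in[\ell]\}$, which has length $b\ell\le c\log n$. We consider the queries that forbid at most $a$ symbols in each position. Such a query is a pattern with zeros at the forbidden pairs and wildcards elsewhere.

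With probability $1-o(1)$ the words have the following three properties.
\begin{itemize}[leftmargin=*]
\item \emph{They are distinct.} This fails with probability at most $n^2b^{-\ell}$.
\item \emph{Any $\beta$ of them show more than $b/2$ different symbols in each of at least $\ell/2$ positions.} Otherwise there are $\beta$ words, a set $J$ of at least $\ell/2$ positions, and for each $i\in J$ a set of at most $b/2$ symbols containing the $i$th symbols of all these words. Since $n\le2^{\ell/4}$, a union bound shows that this has probability at most
\[
n^\beta\cdot2^\ell\cdot2^{b\ell}\cdot2^{-\beta\ell/2}\le2^{(1+b-\beta/4)\ell}=2^{-(b-1)\ell}.
\]
\item \emph{Every query considered has at least $\frac12n^{1-12a/b}\ge\frac12n^{1-84a/c}$ matches.} A fixed query has at least $n(1-a/b)^\ell\ge ne^{-2a\ell/b}\ge n^{1-12a/b}\ge\sqrt n$ matches in expectation. By a Chernoff bound, it has fewer than half its expected number with probability at most $e^{-\sqrt n/8}$. There are at most $2^{b\ell}\le n^c$ queries.
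\end{itemize}
Fix such a set $P$, and let $\mathcal F$ be given. Form a random query by forbidding $a$ independent uniform samples from $[b]$ in each position. By the second property, any fixed $\beta$ words all match with probability at most $2^{-a\ell/2}\le n^{-2a}$. Writing $k_Y$ for the number of matches in $Y$, we get
\[
\E\sum_{Y\in\mathcal F:\ |Y|\ge\beta}\binom{k_Y}\beta\Big/\binom{|Y|}\beta\le n^a\cdot n^{-2a}=n^{-a}.
\]
Fix a query for which the sum is at most $n^{-a}$. If $k_Y\ge2c>\beta$, then the bounds $(N/\beta)^\beta\le\binom N\beta\le(eN/\beta)^\beta$ give $(k_Y/(e|Y|))^\beta\le n^{-a}$. Hence $k_Y\le e\,n^{-a/\beta}|Y|\le e\,n^{-a/(2c)}|Y|$.
\end{proof}

\begin{corollary}\label{cor:models}
Fix $a$ and $c$ as above. For partial match in dimension at most $c\log n$ and all large $n$:
\begin{enumerate}[leftmargin=*]
\item a semigroup data structure of size at most $n^a$ has worst-case query time at least $n^{1-84a/c}/(4c)$;
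\item if a pointer machine data structure of size $o(n^a)$ reports all $k$ matches in time $O(T+k)$, then $T\ge\frac12n^{1-84a/c}$.
\end{enumerate}
\end{corollary}

The proof, in Appendix~\ref{app:lower}, uses Chazelle's argument~\cite{chazelle}. Afshani and Nielsen~\cite{an} previously applied that approach to text indexing with wildcards.

\begin{remark}
For $a\ge2$, the saving $O(a/c)$ in the semigroup bound is tight up to a factor $O(\log^2c)$. Use Theorem~\ref{thm:reduction} with $L=t$, and Lemma~\ref{lem:range} in each bucket. Every answer is then a disjoint union of $M^{O(1)}$ lists and at most $ne^{-st/(2d)}$ single points. With the parameters~\eqref{eq:params} for $\rho=a/3$, the size is at most $n^a$ and the saving is $\Omega(a/(c\log^2c))$. With subtraction, Remark~\ref{rem:group} gives a saving of $\Omega(\sqrt{a/c}/\log^{3/2}c)$ in the same space.
\end{remark}

\appendix

\section{Appendix: Omitted Proofs of Section~\ref{sec:prelim}}\label{app:prelim}

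\begin{proof}[Proof of Lemma~\ref{lem:range}]
The empty sets form one list, which is always returned. For each $j\in[t]$, write the sets of size $j$ as increasing $j$-tuples and store them in a range tree. That is, build a balanced binary tree on the tuples sorted by their first entry, with ties broken arbitrarily. Each node has a range tree on the remaining entries of the tuples below it. The lists are the collections below the nodes of the trees for the last entry. A product of $j$ intervals is decomposed into disjoint lists in the usual way, and the search visits at most four nodes at each depth of each tree that it enters.

Let $H=\lceil\log_2n\rceil\le2d$. A node in a tree for the $i$th entry has a depth vector $(a_1,\dots,a_i)$, which records the depths of the nodes through which it is reached, ending with its own depth. It holds at most $2^{H-a_1-\dots-a_i}$ tuples, so $a_1+\dots+a_i\le H$. There are $\binom{H+i}i\le M^{O(1)}$ such vectors. For each vector, a tuple belongs to at most one node, and a search visits at most $4^i$ nodes. Hence the structure can be built in time $|X|M^{O(1)}$, and a search takes time $M^{O(1)}$.

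Write $Q$ as a union of disjoint intervals $I_1<\dots<I_k$, where $k\le d+1$. An increasing $j$-tuple has all its entries in $Q$ if and only if it lies in a product $I_{u_1}\times\dots\times I_{u_j}$ with $u_1\le\dots\le u_j$. These products are disjoint, and there are $\binom{k+j-1}j\le M^{O(1)}$ of them. We search for each one.
\end{proof}

\section{Appendix: Omitted Proofs of Section~\ref{sec:upper}}\label{app:wild}

To prove Theorem~\ref{thm:wild}, we filter on short hashes of the strings and apply cancellation to the original strings. The hashes are random parities, in the spirit of~\cite{kor}. To turn a long string into a short set, we record where it differs from a sampled input string, an idea used in~\cite{ajw}.

We need one standard fact, obtained from suffix trees, matching statistics and lowest common ancestors~\cite[Sections 7.8 and 9.1]{gusfield}. Binary strings of total length $nD$ can be preprocessed in time $O(nD)$ so that the longest common prefix of any two of their suffixes is found in constant time. After $O(D)$ further time spent on a new string of length $D$, the same holds between its suffixes and theirs. In particular, the first $k$ positions at which two such strings differ can be listed in time $O(k)$.

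Fix a pattern $q$ with wildcard set $S$, where $|S|\le w$. Let $q^0$ be $q$ with its wildcards replaced by zeros. A \emph{mismatch} of a string $x$ is a position $i\notin S$ with $x_i\ne q_i$. In this appendix $m(x)$ is the number of mismatches. For $t\le w$, listing the first $w+t+1$ differences between $x$ and $q^0$ decides whether $m(x)\le t$, and finds all mismatches if so. This takes time $O(w)$.

Choose a uniformly random function $h:[D]\to[4w]$ and independent uniform bits $f_1,\dots,f_D$. Define $\phi(x)\in\{0,1\}^{4w}$ by
\[
\phi(x)_j=\bigoplus_{i:\ h(i)=j}f_ix_i .
\]
Call $j\in[4w]$ \emph{clean} if $j\notin h(S)$. Let $\hat m(x)$ be the number of clean $j$ with $\phi(x)_j\ne\phi(q^0)_j$.

\begin{lemma}\label{lem:hash}
If $m(x)=0$, then $\hat m(x)=0$. For every $x$ and every $0<\alpha\le1$,
\[
\E\big[e^{-\alpha\hat m(x)}\big]\le\exp\big(-\alpha\min\{m(x),w\}/8\big).
\]
\end{lemma}

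\begin{proof}
For a clean $j$, the bit $\phi(x)_j\oplus\phi(q^0)_j$ is the parity of the bits $f_i$ over the mismatches $i$ with $h(i)=j$. This proves the first claim. Let $Z$ be the number of clean values that receive a mismatch. Given $h$, the variable $\hat m(x)$ is binomial with parameters $Z$ and $1/2$. Hence $\E[e^{-\alpha\hat m(x)}\mid h]=\eta^Z$, where $\eta=(1+e^{-\alpha})/2\le1-\alpha/4$.

Reveal $h$ on $S$, and then on $k=\min\{m(x),w\}$ mismatches one at a time. At each of these $k$ steps, at most $2w$ of the $4w$ values have been used. So, whatever happened before, the step produces a new clean value with probability at least $1/2$. It follows that $\E[\eta^Z]\le((1+\eta)/2)^k\le(1-\alpha/8)^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Put $d=8w$, and choose $t$, $s$ and $L$ for this dimension as in the proof of Theorem~\ref{thm:main}, with a sufficiently small constant $\gamma$. Then $t\le w$. If $t\ge1$, also set
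\[
\alpha=t/L,\qquad B=\lceil48/\alpha\rceil,\qquad r=\lfloor t/B\rfloor>\frac{t^2}{49L}-1.
\]
If $t=0$ or $r=0$, then $\delta(c,\rho)\log n=O(1)$, and we test each string in time $O(w)$. Assume from now on that $r\ge1$.

\emph{Preprocessing.} Apply Theorem~\ref{thm:reduction} to the points $(\phi(x),-\phi(x))\in\R^d$. Choose one uniformly random $t$-element set $\sigma\subseteq[L]$. In each bucket, apply Lemma~\ref{lem:range} to the samples $\tilde x[\sigma]$. We regard the resulting lists as lists of input strings.

For each list $Y$, independently choose a uniformly random \emph{center} $z\in Y$, and write $\Delta(x)=\{i:x_i\ne z_i\}$. For $A\subseteq[D]$ with $|A|\le t$, define the collection
\[
Y^A=\{\Delta(x)\setminus A:\ x\in Y,\ A\subseteq\Delta(x),\ |\Delta(x)|\le2w\}.
\]
In time $O(w)$ we can compute $\Delta(x)$ or see that it is too large. A string of $Y$ contributes to at most $\binom{2w}{\le t}\le M^{O(1)}$ of these collections. Store the nonempty ones sorted by $A$, and apply Lemma~\ref{lem:cancel} to each. The total time is $O(nD)+n(2d/t)^{O(s)}=O(nD+n^{1+\rho})$.

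\emph{Query.} Form the box that requires $\phi(x)_j=\phi(q^0)_j$ for clean $j$, and $0\le\phi(x)_j\le1$ for all other $j$. In the corresponding dominance query, $x$ violates exactly $\hat m(x)$ coordinates. Theorem~\ref{thm:reduction} gives a collection $R$, which we scan, and some buckets. In each of these buckets, Lemma~\ref{lem:range} gives the lists of strings whose samples contain no violation. We obtain $M^{O(1)}$ disjoint lists, whose members we call \emph{survivors}. Every match lies in $R$ or in exactly one of these lists.

Consider one such list $Y$, with center $z$. If $m(z)>t$, scan $Y$. Otherwise let $A$ be the set of mismatches of $z$. The mismatches of any $x\in Y$ are the positions outside $S$ that belong to exactly one of $\Delta(x)$ and $A$. Thus every match satisfies $A\subseteq\Delta(x)\subseteq A\cup S$, and contributes to $Y^A$. Moreover, every $x$ that contributes to $Y^A$ satisfies
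\[
|(\Delta(x)\setminus A)\setminus S|=m(x)\le2w.
\]
So we count the matches in $Y$ by querying $Y^A$ with $S$, which is a union of at most $w$ one-point intervals. If $Y^A$ is empty, the count is zero. The answer is correct for all random choices.

\emph{Query time.} Computing $\phi(q^0)$ and preparing the string comparisons takes time $O(D+w)$. The buckets are determined by $h$ and $f$, which are independent of $\sigma$. Lemmas~\ref{lem:sample} and~\ref{lem:hash} therefore give
\begin{equation}\label{eq:survive}
\Pr[x\text{ survives}]\le\E\big[e^{-\alpha\hat m(x)}\big]\le\exp\big(-\alpha\min\{m(x),w\}/8\big).
\end{equation}
Apart from an additive $M^{O(1)}$ and a factor $w^{O(1)}$, the remaining cost has three parts.
\begin{enumerate}[leftmargin=*]
\item Scanning $R$ costs at most $n\exp(-sL/(2d))$.
\item The selected lists do not depend on the centers. A selected list is scanned with probability equal to the fraction of its strings that have $m(x)>t$. So the expected total size of the scanned lists equals the expected number of survivors with $m(x)>t$. By~\eqref{eq:survive}, this is at most $n\exp(-t^2/(8L))$.
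\item The calls to Lemma~\ref{lem:cancel} cost at most $B^{-r}\sum\binom{m(x)}r$, where the sum is over survivors with $m(x)\le2w$. For these strings $\min\{m(x),w\}\ge m(x)/2$. By~\eqref{eq:survive}, and by~\eqref{eq:moment} with $\alpha/16$ in place of $\alpha$, the expectation is at most
\[
n\Big(\frac{16}{\alpha B}\Big)^r\le n\,3^{-r}\le n\exp\big(1-t^2/(49L)\big).
\]
\end{enumerate}
By~\eqref{eq:balance} and~\eqref{eq:params}, each part is $O(n^{1-\Omega(\delta(c,\rho))})$.

To return a match, use a balanced binary tree over the input as in the proof of Theorem~\ref{thm:main}. All its counting structures share $h$, $f$ and the string comparison structure, so the terms $O(nD)$ and $O(D)$ are paid once. The descent is determined by exact counts, and hence does not depend on the random choices. The expected costs of its $O(\log n)$ queries therefore add.
\end{proof}

\section{Appendix: Omitted Proofs of Section~\ref{sec:lower}}\label{app:lower}

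\begin{proof}[Proof of Corollary~\ref{cor:models}]
Use the input $P$ of Theorem~\ref{thm:lower}, and take $n$ large enough that $e\,n^{-a/(2c)}<1$. For any family $\mathcal F$ of at most $n^a$ subsets, the theorem gives a query with $k\ge\frac12n^{1-84a/c}$ matches, such that every member of $\mathcal F$ consisting only of matches has fewer than $2c$ elements.

For the first part, let $\mathcal F$ be the family of stored subsets. Each subset used for this query consists only of matches, so at least $k/(2c)$ subsets are needed.

For the second part, suppose that every query explores at most $C(T+k)$ nodes, for a constant $C$, and that $T<\frac12n^{1-84a/c}$. Put $g=\lceil2c\rceil$. For each node $v$, include in $\mathcal F$ all $g$-element sets of points held within directed distance $8Cg$ of $v$. Each node contributes a bounded number of sets, so $|\mathcal F|\le n^a$ for large $n$.

The resulting query has $k>T$, and so it explores a rooted tree with at most $2Ck$ nodes. In a depth-first tour of this tree, mark the first visit to a copy of each match. The tour has length at most $4Ck$. It contains $\lfloor k/g\rfloor\ge k/(2g)$ disjoint stretches with $g$ marks each, so one of these stretches has length at most $8Cg$. Its nodes form a connected subtree, and all of them lie within directed distance $8Cg$ of the top node of that subtree. Thus $\mathcal F$ has a member consisting of $g\ge2c$ matches, which is a contradiction.
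\end{proof}

\end{document}
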